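\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sym}{\operatorname{Sym}}
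\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}

\title[Shapes of cubic fields at the mean spacing]{The Shapes of Cubic Fields at the Scale of the Mean Spacing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine the local statistics of the shapes of cubic fields ordered by discriminant. The shapes equidistribute in almost all discs down to the mean spacing, where they converge to an explicit point process. Distinct shapes have Poissonian pair correlation, although the process is not Poisson.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main theorem}\label{sec:intro}

In this paper we determine how the shapes of cubic fields are distributed on the smallest scale. The twisted Shintani zeta functions of Hough \cite{H17} and Hough--Lee \cite{HL20}, extended to number fields by Lee and Takloo-Bighash \cite{LT1,LT2}, measure how evenly these shapes fill the modular surface. The number of cubic fields of discriminant at most $X$ has order $X$, so their shapes have mean spacing about $X^{-1/2}$. In spectral terms, this scale corresponds to twisting forms of frequency $X^{1/2}$.

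Terr \cite{Terr} proved that the shapes equidistribute, and Bhargava and Harron \cite{BH} extended this to degrees four and five. Hough \cite{H19} bounded the smoothed Weyl sum of a fixed cusp form by $X^{2/3+\eps}$. For a fixed Eisenstein series, Hough and Lee \cite{HL24} found a main term of order $X^{11/12}$. In all these results the test function is fixed as $X$ grows. We prove equidistribution in almost all discs in the largest possible range of radii, find the limit law at the end of that range, and compute the pair correlation. As far as we know, no such statistic was previously known for shapes of number fields.

The proof attaches a lattice in $\R^4$ to each point of the modular surface and applies Ratner's theory. This suffices for the limit law. It does not suffice for the pair correlation: for totally real fields, a positive part of the second moment escapes to infinity in the space of lattices. Our main task is to show that only pairs of fields with exactly the same shape escape.

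\subsection{Cubic fields and their shapes}
For a cubic field $K$ define $\ell\colon K\to\C$ in terms of its embeddings by
\[
 \ell=\sigma_1+e^{2\pi i/3}\sigma_2+e^{4\pi i/3}\sigma_3
 \quad\text{or}\quad \ell=\sigma_\C-\sigma_\R,
\]
according as $K$ is totally real or complex. Then $\ell(\mathcal O_K)\simeq\mathcal O_K/\Z$ is a lattice in $\C$. Its similarity class is the \emph{shape}
\[
 z_K\in\cS=\PGL_2(\Z)\backslash\HH .
\]
For totally real $K$ this is the usual shape, given by projecting $\mathcal O_K$ orthogonally to $1$. For complex $K$ it is the point at which the twisted zeta functions evaluate a Maass form or Eisenstein series, with the base point chosen in \cite{HL24}. For complex fields the convention of \cite{Terr,BH} differs from ours by a stretch of the imaginary axis, and our results do not cover it.

We give $\HH$ and $\cS$ the hyperbolic distance $d$ and area $\mu$, so that $\mu(\cS)=\pi/6$. Fix a sign $\pm$ for the rest of the paper. Let $\cK(X)$ be the set of isomorphism classes of cubic fields with $0<\pm\Disc K\le X$. Davenport and Heilbronn \cite{DH} proved that
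\begin{equation}\label{eq:DH}
 |\cK(X)|\sim\varrho\,\mu(\cS),\qquad
 \varrho=\frac{X}{2\pi\zeta(3)}\ \ (\text{sign }+),\qquad
 \varrho=\frac{3X}{2\pi\zeta(3)}\ \ (\text{sign }-).
\end{equation}
Let $N_X(z,r)$ be the number of $K\in\cK(X)$ with $d(z,z_K)\le r$. Put $G=\SL_2(\R)$ and $\fc(z)=(z-i)/(z+i)$. For $g\in G$ define a measure on $\C$ by
\begin{equation}\label{eq:XiX}
 \Xi_X(g)=\sum_{K\in\cK(X)}\ \sum_{z\in\HH\text{ over }z_K}
 \delta_{2\sqrt\varrho\,\fc(gz)}.
\end{equation}
It records the shapes near $g^{-1}i$, magnified to have density one.

\subsection{The limiting process and the main theorem}
Identify $\Z_p^4$ with the binary cubic forms over $\Z_p$. Let $\cM_p$ be the set of forms whose cubic ring is maximal, and put $\cM=\prod_p\cM_p\subset\widehat\Z^4$. Identify $\R^4$ with $\C^2$. Choose $(h,k)$ according to the invariant probability measure on
\[
 \mathcal X=\bigl(\SL_4(\R)\times\SL_4(\widehat\Z)\bigr)/\SL_4(\Z),
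\]
and write $hf=(\alpha_f,\beta_f)$ for $f\in\Z^4$. Define
\begin{equation}\label{eq:Xi}
 \Xi=\sum_{\substack{f\in\Z^4/\pm1\\ kf\in\cM,\ 0<|\alpha_f|\le1}}
 \delta_{\kappa\beta_f/\alpha_f},
 \qquad \kappa=\Bigl(\frac{3}{2\pi\zeta(3)}\Bigr)^{1/2}.
\end{equation}
This process does not depend on the sign. Measures on $\C$ carry the vague topology, and $B_A\subset\C$ is the disc of area $A$ about the origin.

\begin{theorem}\label{thm:main}
For either sign the following statements hold, with limits taken as $X\to\infty$.
\begin{enumerate}[\upshape(i)]
\item If $r=r(X)\to0$ and $Xr^2\to\infty$, then
\[
 \int_\cS\left|\frac{N_X(z,r)}{\pi r^2\varrho}-1\right|d\mu(z)\longrightarrow0.
\]
\item If $g$ has any fixed absolutely continuous law on $G$, then $\Xi_X(g)$ converges in distribution to $\Xi$.
\item For every $A>0$,
\[
 \frac{\#\{(K,K')\in\cK(X)^2:\ 0<\pi\varrho\,d(z_K,z_{K'})^2\le A\}}{|\cK(X)|}
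 \longrightarrow A.
\]
\item Distinct complex fields have distinct shapes. The number of ordered pairs of distinct totally real fields in $\cK(X)$ with the same shape is asymptotic to $c_0X$, where $c_0>0$ is given by \eqref{eq:c0}.
\item The process $\Xi$ is simple, and $\Xi(B_A)$ has mean and variance $A$. It is not Poisson: for $A\ge1$,
\[
 \EE\,\Xi(B_A)^4=\infty,\qquad \mathbb P\bigl(\Xi(B_A)=0\bigr)\gg A^{-2}.
\]
\end{enumerate}
\end{theorem}

By (ii) and (v), the range of $r$ in (i) is best possible. The average over $z$ is also necessary, because there are empty discs of radius $\gg X^{-1/4}$ (Proposition~\ref{prop:holes}). Part (iii) counts all fields, with no cutoff in the cusp. We obtain no rates of convergence.

Put $W_X(\varphi)=\sum_{K\in\cK(X)}\varphi(z_K)$. These are the Weyl sums that the twisted zeta functions are used to estimate. They exhibit square-root cancellation on average over the spectrum.

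\begin{corollary}\label{cor:weyl}
Let $\varphi_j$ be an orthonormal basis of Maass cusp forms on $\cS$, with eigenvalues $\frac14+\nu_j^2$. Let $E_\nu$ be the Eisenstein series at $\frac12+i\nu$. For $T\ge X^{1/2}\ge1$,
\[
 \sum_{|\nu_j|\le T}|W_X(\varphi_j)|^2+\int_{-T}^T|W_X(E_\nu)|^2\,d\nu\ll XT^2 .
\]
\end{corollary}

\subsection{Structure of proof and relation to earlier work}
Section~\ref{sec:coords} introduces coordinates on binary cubic forms and bounds the frequency of short vectors. Section~\ref{sec:moments} computes two moments of $\Xi$. Section~\ref{sec:limit} proves (i) and (ii). Section~\ref{sec:planes} contains the main estimate, and Section~\ref{sec:pairs} deduces (iii) from it. Section~\ref{sec:exceptional} treats repeated shapes and proves (iv) and Corollary~\ref{cor:weyl}. Appendix~\ref{app:poisson} completes (v).

Deriving spacing laws from random lattices is the method of Elkies--McMullen \cite{EM} and Marklof--Str\"ombergsson \cite{MSt}; see \cite{MW} for another arithmetic application. El-Baz, Marklof and Vinogradov \cite{EMV} found Poissonian pair correlation with a non-Poisson limit for directions in affine lattices. Our equidistribution statement is of the kind studied by Eskin, Mozes and Shah \cite{EMS}. The planes that cause escape of mass are analogous to the exceptional subspaces of Eskin, Margulis and Mozes \cite{EMM} for quadratic forms of signature $(2,2)$. The covering argument in Lemma~\ref{lem:avoid} follows Dani--Margulis \cite{DM} and Kleinbock--Margulis \cite{KM}.

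\subsection{The random lattice method}
The classical example concerns Farey fractions. Those of denominator at most $t$ within $O(t^{-2})$ of $x$ correspond to primitive vectors of bounded length in the lattice $\{(q/t,\,t(p-qx)):p,q\in\Z\}$. For random $x$ and large $t$, this lattice is nearly Haar distributed.

The same idea applies here because the real cubic forms of a given shape and sign fill a \emph{linear} plane. Forms of discriminant $O(t^4)$ with shape within $O(t^{-2})$ of $z$ thus lie in a box with sides $t,t,t^{-1},t^{-1}$. Rescale this box to a cube. As $z$ varies, the rescaled lattice of integral forms runs over a translate of a periodic $\SL_2(\R)$-orbit in $\SL_4(\R)/\SL_4(\Z)$. The only connected group strictly between $\SL_2(\R)$ and $\SL_4(\R)$ is symplectic, and the rescaling expands its invariant bivector. This forces equidistribution.

\section{Coordinates and lattice estimates}\label{sec:coords}

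Write $\Gamma=\SL_2(\Z)$, and let $D(z,r)\subset\HH$ be the closed disc of radius $r$ about $z$.

\subsection{Binary cubic forms}
Let $V=\R^4$ be the space of forms $f=c_1x^3+c_2x^2y+c_3xy^2+c_4y^3$, with the action $gf=f\circ g^{-1}$, and put $V_\Z=\Z^4$. We regard $G$ as a subgroup of $\SL_4(\R)$ through this action. It preserves the pairing
\[
 [f,f']=c_1c_4'-\tfrac13c_2c_3'+\tfrac13c_3c_2'-c_4c_1',
\]
for which the dual lattice of $V_\Z$ is contained in $V_\Z$.

Call $f$ \emph{admissible} if $\pm\Disc f>0$. For such $f$ let $z_f\in\HH$ be the root $x/y$ of the Hessian of $f$ (sign $+$) or of $f$ itself (sign $-$). The map $f\mapsto z_f$ is equivariant for $G$ and $\GL_2(\Z)$, where matrices of determinant $-1$ act on $\HH$ antiholomorphically. We use the following standard facts \cite{DH,Shintani,BST}.
\begin{enumerate}[(F1)]
\item The index form gives a discriminant-preserving bijection between cubic fields and $\GL_2(\Z)$-classes of irreducible forms in $V_\Z\cap\cM$. The stabilizer of $\{f,-f\}$ in $\PGL_2(\Z)$ has order $|\Aut K|\in\{1,3\}$. There are $O(X^{1/2})$ cyclic fields in $\cK(X)$.
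\item The set $\cM_p$ is a union of classes modulo $p^2$, contains no multiple of $p$, and has volume $(1-p^{-2})(1-p^{-3})$.
\item There are $O(X)$ classes under $\Gamma$ of integral forms with $0<|\Disc f|\le X$. Uniformly in $p$, only $O(X/p^2)$ of the irreducible ones lie outside $\cM_p$.
\end{enumerate}
The index form is proportional to $\prod_{i<j}(\sigma_i-\sigma_j)$, hence to $\Im(\ell^3)$ or $|\ell|^2\Im\ell$. In both cases $z_f$ is a root of $|\ell|^2$, and therefore lies over $z_K$.

\subsection{Coordinates}
Put $U=x-iy$ and write
\[
 f=PU^3-3QU^2\bar U-3\bar QU\bar U^2+\bar P\bar U^3,\qquad P,Q\in\C.
\]
Thus $c_1=\Re(2P-6Q)$, $c_2=\Im(6P-6Q)$, $c_3=-\Re(6P+6Q)$ and $c_4=-\Im(2P+6Q)$. Define
\[
 (\alpha,\beta)=1728^{1/4}(P,Q)\ \ (\text{sign }+),\qquad
 (\alpha,\beta)=5184^{1/4}(\bar Q,\bar P/3)\ \ (\text{sign }-).
\]
The admissible forms with $z_f=i$ are the nonzero vectors of the plane $\Pi=\{\beta=0\}$, and $|\Disc f|=|\alpha|^4$ on $\Pi$. The real linear map $f\mapsto(\alpha,\beta)$ has determinant $1/m$, with $m=4/3$ or $m=4$ respectively. In both cases
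\begin{equation}\label{eq:normalization}
 2\sqrt\varrho=\kappa\sqrt m\,X^{1/2}.
\end{equation}

Put $\|f\|^2=|\alpha|^2+|\beta|^2$. Let $e_1,\dots,e_4$ be the orthonormal basis $(1,0)$, $(i,0)$, $(0,1)$, $(0,i)$, and write $e_{jk}=e_j\wedge e_k$. We identify $\wedge^4V$ with $\R$ by means of $e_{12}\wedge e_{34}$.

Rotations multiply $\alpha$ and $\beta$ by complex numbers of modulus one. The two coordinate planes are inequivalent representations of $\SO(2)$, so they are orthogonal for $[\,,]$. The $G$-invariant bivectors form a line, spanned by a primitive $\omega\in\wedge^2V_\Z$, and
\begin{equation}\label{eq:omega}
 \omega=\omega_1e_{12}+\omega_2e_{34},\qquad\omega_1\omega_2\ne0.
\end{equation}

Define elements of $\SL_4(\R)$ by
\[
 a_t(\alpha,\beta)=(\alpha/t,\,t\beta),\qquad n(\xi)(\alpha,\beta)=(\alpha,\,\beta+\xi\alpha).
\]
For $|w|<1$ let $p_w\in G$ act on forms by the substitution $U\mapsto(U-w\bar U)/\sqrt{1-|w|^2}$. Then $\fc(p_wi)=w$.

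\begin{lemma}\label{lem:local}
Fix $C\ge1$ and let $t$ be large.
\begin{enumerate}[\upshape(a)]
\item For $|\xi|\le C$ one has $a_tp_{\xi/t^2}a_t^{-1}=n(\xi)+O_C(t^{-2})$.
\item If $\alpha\ne0$ and $|\beta/\alpha|$ is sufficiently small, then $f=(\alpha,\beta)$ is admissible, and
\[
 |\Disc f|=|\alpha|^4\bigl(1+O(|\beta/\alpha|)\bigr),\qquad
 \fc(z_f)=\frac\beta\alpha\bigl(1+O(|\beta/\alpha|)\bigr).
\]
\item If $f$ is admissible, $|\Disc f|\le t^4$ and $d(i,z_f)\le Ct^{-2}$, then $\|a_tf\|\ll_C1$.
\end{enumerate}
\end{lemma}
\begin{proof}
To first order in $w$, the element $p_w$ sends $(P,Q)$ to
\[
 (P+3\bar wQ,\ Q+wP-2\bar w\bar Q).
\]
For either sign, therefore, $p_w-1$ has norm $O(|w|)$, and its block from the $\alpha$-plane to the $\beta$-plane is multiplication by $w$ up to $O(|w|^2)$. Conjugation by $a_t$ multiplies this block by $t^2$ and does not enlarge the others. This proves (a).

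An admissible form with $\fc(z_f)=w$ equals $p_w(\alpha_0,0)$, where $|\alpha_0|^4=|\Disc f|$. Together with (a), this gives (c). For small $w$ it also gives $\alpha=\alpha_0(1+O(|w|))$ and $\beta=\alpha_0w(1+O(|w|))$. In (b), the form $f/|\alpha|$ is close to the unit circle of $\Pi$. By continuity $f$ is admissible and $w$ is small, and (b) follows.
\end{proof}

For $z\in\HH$ choose $g_z\in G$ with $g_zz=i$. For $v$ in $V$ or $\wedge^2V$, and for $u\in\wedge^2V$, put
\[
 \|v\|_{z,t}=\|a_tg_zv\|,\qquad \phi_u(z)=(g_zu)\wedge e_{12}.
\]
Neither depends on the choice of $g_z$. The number $\phi_u(z)$ is the $e_{34}$-coordinate of $g_zu$. The map $a_t$ multiplies $e_{34}$ by $t^2$ and $e_{12}$ by $t^{-2}$, and it fixes the other four basis bivectors.

We use the following case of the Remez inequality \cite{BG}. If $F\ne0$ is a real polynomial of degree at most two on a Euclidean disc, then $|F|\le\eps\sup|F|$ on a subset of relative area $O(\eps^{1/2})$.

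\begin{lemma}\label{lem:curvature}
Let $0\ne u\in\wedge^2V$ and $D=D(z_0,r)$, where $0<r\le1$. Then
\[
 \sup_D|\phi_u|\gg r^2\|g_{z_0}u\|,\qquad
 \mu\{z\in D:|\phi_u(z)|\le\eps\sup_D|\phi_u|\}\ll\eps^{1/2}\mu(D).
\]
\end{lemma}
\begin{proof}
We may take $z_0=i$. Note that $\phi_u(gi)=u\wedge ge_{12}$. Both $\wedge^2V$ and $\Sym^2(\Sym^2)$ are isomorphic to $\Sym^0\oplus\Sym^4$, and each summand has exactly one $\SO(2)$-fixed line. The fixed vector $e_{12}$ has a nonzero component in each summand, since it is not a multiple of $\omega$ and $[e_1,e_2]\ne0$. The same holds for $q\otimes q$, where $q=x^2+y^2$, since it is not $G$-invariant and $q$ has nonzero discriminant. Hence some $G$-isomorphism carries $e_{12}$ to $q\otimes q$.

The orbit $Gq$ is a sheet of a hyperboloid. In a suitable basis it consists of the vectors $(1,\mathbf k)/\sqrt{1-|\mathbf k|^2}$, where $\mathbf k\in\R^2$ is the coordinate of the Klein model and $|\mathbf k|=\tanh d(i,z)$. Thus
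\[
 \phi_u=F_u(\mathbf k)/(1-|\mathbf k|^2),
\]
where $u\mapsto F_u$ is a linear isomorphism onto the polynomials of degree at most two. The first assertion follows by scaling, and the second from the Remez inequality.
\end{proof}

\subsection{Reduction theory}
Let $\cF$ be the standard fundamental domain for $\Gamma$. Its right half $\cF_0$ is a fundamental domain for $\PGL_2(\Z)$. Put $Y(z)=(\Im z)^{3/2}$ and
\[
 \fS=\{|\Re z|\le1,\ \Im z\ge\tfrac12\},\qquad \fS(T)=\{z\in\fS:Y(z)\le T\}.
\]
Finitely many translates of $\cF$ cover $\fS$, and $\mu(\fS\setminus\fS(T))\ll T^{-2/3}$. Taking $g_z$ upper triangular, we find for $z\in\fS$, $f\in V$ and $u\in\wedge^2V$ that
\begin{equation}\label{eq:height}
 \|f\|\ll Y(z)\|g_zf\|,\qquad \|u\|\ll Y(z)^2\|g_zu\|,\qquad Y(z)|f(1,0)|\ll\|g_zf\|.
\end{equation}

\subsection{Lattice bounds}
Let $\lambda_1\le\dots\le\lambda_4$ be the successive minima of $a_tg_zV_\Z$. Their product is $\asymp1$. Put
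\[
 \fa(z,t)=\max(1,\lambda_1^{-1},\lambda_4).
\]

\begin{lemma}\label{lem:short}
Fix $C\ge1$. For $t,T\ge1$ and measurable $\Omega\subset\fS(Ct)$,
\[
 \mu\{z\in\fS(Ct):\fa(z,t)>T\}\ll_CT^{-4},\qquad
 \int_\Omega\fa(z,t)^2\,d\mu\ll_C\mu(\Omega)^{1/2}.
\]
\end{lemma}
\begin{proof}
Suppose that $z\in\fS(Ct)$, $0\ne f\in V_\Z$ and $\|f\|_{z,t}\le\eps$, with $\eps$ small in terms of $C$. Then $g_zf=(\alpha,\beta)$ satisfies $|\alpha|\le\eps t$ and $|\beta|\le\eps/t$, while $\|g_zf\|\gg_C1/t$ by \eqref{eq:height}. So Lemma~\ref{lem:local}(b) applies, and gives
\[
 0<|\Disc f|\ll(\eps t)^4,\qquad d(z,z_f)\ll\eps t^{-1}|\Disc f|^{-1/4}.
\]
Modulo $\Gamma$, each class of forms accounts for one disc of points $z$. By (F3) these discs have total area
\[
 \ll\eps^2t^{-2}\sum_{0<|\Disc f|\ll(\eps t)^4}|\Disc f|^{-1/2}\ll\eps^4 .
\]
This treats $\lambda_1$. If $\lambda_4>T$, then the dual lattice for $[\,,]$ has a nonzero vector of length $\ll1/T$. That lattice is contained in $a_t^{-1}g_zV_\Z$. Changing the fixed sign replaces $a_t$ by $a_t^{-1}$ and the norm by an equivalent one, so the same bound applies. For the second assertion, integrate $T\min(\mu(\Omega),T^{-4})$ over $T>0$.
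\end{proof}

\begin{lemma}\label{lem:count}
For $H\ge1$,
\begin{align*}
 \#\{f\in V_\Z:\|f\|_{z,t}\le H\}&\ll H^4\fa(z,t)^2,\\
 \#\{u\in\wedge^2V_\Z:\|u\|_{z,t}\le H\}&\ll H^6\fa(z,t)^2.
\end{align*}
\end{lemma}
\begin{proof}
Use a reduced basis. The first count is $\ll H^4\prod_j\max(1,\lambda_j^{-1})$, and the product is $\ll\max(1,\lambda_1^{-2},\lambda_4)$. The second is $\ll H^6\prod_{j<k}\max(1,(\lambda_j\lambda_k)^{-1})$. Grouping complementary pairs of indices, we see that this product is
\[
 \asymp\frac1{\lambda_1\lambda_2\cdot\lambda_1\lambda_3\cdot\min(\lambda_1\lambda_4,\lambda_2\lambda_3)}
 \asymp\max(\lambda_1^{-2},\lambda_4^2).\qedhere
\]
\end{proof}

\section{The limiting process and its moments}\label{sec:moments}

Define $\Xi^M$ as in \eqref{eq:Xi}, but impose the condition $(kf)_p\in\cM_p$ only for $p\le M$. We write $|B|$ for Lebesgue measure.

\begin{lemma}\label{lem:moments}
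For Borel sets $B\subset\C$,
\[
 \EE\,\Xi(B)=|B|,\qquad \EE\,\Xi^M(B)=|B|\prod_{p>M}\vol(\cM_p)^{-1}.
\]
For a Borel set $B'\subset\C^2$, the expected number of ordered pairs of distinct terms of \eqref{eq:Xi} located in $B'$ is $|B'|$. In particular $\Xi$ is simple, and $\Xi(B_A)$ has variance $A$.
\end{lemma}
\begin{proof}
By strong approximation, $\mathcal X=\SL_4(\mathbb A)/\SL_4(\Q)$. We use the adelic form of Siegel's mean value theorem \cite{Weil}: for $j=1,2$ and measurable $\Psi\ge0$ on $(\mathbb A^4)^j$,
\[
 \int_{\mathcal X}\sum_{\substack{f_1,\dots,f_j\in\Q^4\\ \text{independent}}}
 \Psi(xf_1,\dots,xf_j)\,dx=\int_{(\mathbb A^4)^j}\Psi .
\]
The set $\{0<|\alpha|\le1,\ \kappa\beta/\alpha\in B\}$ has volume $\pi|B|/(2\kappa^2)$. Allowing for $f\sim-f$ and using (F2), we obtain
\[
 \EE\,\Xi(B)=\frac12\cdot\frac1{\zeta(2)\zeta(3)}\cdot\frac{\pi|B|}{2\kappa^2}=|B|,
\]
and similarly for $\Xi^M$. Every $f$ in \eqref{eq:Xi} is primitive by (F2). Distinct terms therefore come from independent vectors, and the case $j=2$ gives the remaining assertions.
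\end{proof}

\section{A translated periodic orbit and the limit law}\label{sec:limit}

Let $\Gamma_N$ be the principal congruence subgroup of level $N$ in $\SL_4(\Z)$. We need the theorem of Mozes and Shah \cite[Theorem~1.1]{MS}, which rests on Ratner's measure classification \cite{Ratner}. Let $\sigma_j$ be probability measures on $\SL_4(\R)/\Gamma_N$, each invariant and ergodic under some unipotent one-parameter subgroup, and suppose that they converge to a probability measure $\sigma$. Then $\sigma$ is the homogeneous measure on a closed set $hL\Gamma_N/\Gamma_N$, where $L$ is a closed connected subgroup. Moreover there are group elements $\epsilon_j\to1$ with $\epsilon_j\operatorname{supp}\sigma_j\subset\operatorname{supp}\sigma$ for all large $j$.

\begin{proposition}\label{prop:equi}
If $g$ has an absolutely continuous law on $G$, then the law of $a_tg\Gamma_N$ tends to the Haar probability measure on $\SL_4(\R)/\Gamma_N$ as $t\to\infty$.
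\end{proposition}
\begin{proof}
First let $\sigma_t$ be the translate by $a_t$ of the invariant probability measure on the periodic orbit $G\Gamma_N/\Gamma_N$. It is invariant and ergodic under a conjugate of the horocycle flow. By Lemma~\ref{lem:short}, the lattices with a nonzero vector shorter than $\eps$ have $\sigma_t$-measure $O(\eps^4+t^{-2/3})$. By Mahler's criterion, any limit $\sigma$ along a sequence $t_j\to\infty$ is thus a probability measure.

Take $h,L,\epsilon_j$ as above, and write $\epsilon_ja_{t_j}=hl_j\gamma_j$ with $l_j\in L$ and $\gamma_j\in\Gamma_N$. Then $\gamma_jG\subset L\Gamma_N$, and connectedness gives $G\subset\gamma_j^{-1}L\gamma_j$. As a representation of $G$,
\[
 \mathfrak{sl}_4=\Sym^2\oplus\Sym^4\oplus\Sym^6,
\]
where $\Sym^2$ is the Lie algebra of $G$ and $\Sym^2\oplus\Sym^6=\mathfrak{sp}_4$ is the stabilizer of $\omega$. Since $(\mathfrak{sl}_4,\mathfrak{sp}_4)$ is a symmetric pair, $\Sym^4+[\Sym^4,\Sym^4]$ is an ideal, and so is all of $\mathfrak{sl}_4$. Every proper subalgebra containing $\Sym^2$ therefore lies in $\mathfrak{sp}_4$.

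Suppose that $L\ne\SL_4(\R)$. Then $L$ fixes each of the primitive integral vectors $\gamma_j\omega$. It fixes at most a line, because it contains a conjugate of $G$. So $\gamma_j\omega$ is constant up to sign, and $a_{t_j}\omega=\epsilon_j^{-1}h\gamma_j\omega$ is bounded. This contradicts \eqref{eq:omega}. Hence $\sigma_t$ tends to Haar measure.

In general, approximation in total variation lets us assume that $g$ has a bounded, compactly supported density. The law of $a_tg\Gamma_N$ is then at most a constant times $\sigma_t$. Each of its limits is therefore an absolutely continuous probability measure. Left translation by $p_{\xi/t^2}$ changes the law of $g$ by $o(1)$ in total variation, so Lemma~\ref{lem:local}(a) shows that the limit is invariant under every $n(\xi)$. This noncompact group acts ergodically for Haar measure \cite{Moore}, so the limit is Haar measure.
\end{proof}

Let $\cR(X)$ be the set of irreducible admissible forms in $V_\Z\cap\cM$ with $|\Disc f|\le X$, taken modulo $\pm1$. Put
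\[
 \widetilde\Xi_X(g)=\sum_{f\in\cR(X)}\delta_{2\sqrt\varrho\,\fc(gz_f)},\qquad
 \widetilde N_X(z,r)=\#\{f\in\cR(X):d(z,z_f)\le r\}.
\]
By (F1), these differ from $\Xi_X$ and $N_X$ only because of the lines fixed by reflections in $\PGL_2(\Z)$. If $g^{-1}i$ lies on none of these lines, then $\widetilde\Xi_X(g)$ and $\Xi_X(g)$ agree on any given bounded set for large $X$. Also $N_X(z,r)\le\widetilde N_X(z,r)$, with equality if $D(z,r)$ meets none of the lines.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
It is enough to treat $\widetilde\Xi_X(g)$ when $g$ has a bounded, compactly supported density. Put $t=X^{1/4}$, fix $M$, and set $N=\prod_{p\le M}p^2$. Define $\widetilde\Xi_X^M$ by allowing reducible forms and imposing $f\in\cM_p$ only for $p\le M$. By (F2), $\widetilde\Xi^M_X(g)=\Theta_t(a_tg\Gamma_N)$, where
\[
 \Theta_t(h\Gamma_N)=\sum_f\delta_{2\sqrt\varrho\,\fc(z_{f^*})},\qquad f^*=a_t^{-1}hf.
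\]
The sum runs over $f\in V_\Z/\pm1$ with $f\in\cM_p$ for $p\le M$ and $0<\pm\Disc f^*\le t^4$.

For almost every $h$, no nonzero vector of $hV_\Z$ has $|\alpha|\in\{0,1\}$. Fix such an $h$ and let $h_t\to h$. By Lemma~\ref{lem:local}(c), the terms of $\Theta_t(h_t\Gamma_N)$ in a bounded set come from a fixed finite set of $f$. If $f\ne0$ and $hf=(\alpha,\beta)$, then Lemma~\ref{lem:local}(b) and \eqref{eq:normalization} show that $f^*=a_t^{-1}h_tf$ is eventually admissible, with
\[
 t^{-4}|\Disc f^*|\to|\alpha|^4,\qquad 2\sqrt\varrho\,\fc(z_{f^*})\to\kappa\sqrt m\,\beta/\alpha .
\]
The map $\iota\colon f\mapsto(\alpha,\sqrt m\,\beta)$ belongs to $\SL_4(\R)$. We have shown that $\Theta_t(h_t\Gamma_N)$ tends to the value of $\Xi^M$ at $(\iota h,1)$. Now $\Xi^M$ factors through the measure-preserving projection $\mathcal X\to\SL_4(\R)/\Gamma_N$. Proposition~\ref{prop:equi} and the extended continuous mapping theorem give $\widetilde\Xi_X^M(g)\to\Xi^M$ in distribution.

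It remains to remove the truncation. Let $B$ be bounded. A given form contributes to $\widetilde\Xi_X^M(g)(B)$ with probability $O(1/X)$. It can contribute only if $z_f$ lies in a fixed compact set, and then $\|f\|\ll X^{1/4}$. There are $o(X)$ reducible forms of this size. Each class has $O(1)$ members with $z_f$ in the compact set, so (F3) gives
\[
 \limsup_{X\to\infty}\EE\,\bigl(\widetilde\Xi_X^M(g)-\widetilde\Xi_X(g)\bigr)(B)\ll\sum_{p>M}p^{-2}.
\]
By Lemma~\ref{lem:moments}, also $\EE(\Xi^M-\Xi)(B)\to0$ as $M\to\infty$. Both differences are nonnegative integer-valued measures, so they vanish on $B$ with probability close to one. Letting $M\to\infty$ completes the proof.
\end{proof}

From now on put $r_A=(A/\pi\varrho)^{1/2}$, and write $\mu_r\sim\pi r^2$ for the area of $D(z,r)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
Put $F_r(z)=\widetilde N_X(z,r)/(\varrho\mu_r)$, and take $L^1$-norms for the normalized area on $\cS$. Unfolding gives
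\[
 \int_\cS\widetilde N_X(z,r)\,d\mu=\mu_r\sum_{K\in\cK(X)}|\Aut K|^{-1}.
\]
So the mean of $F_r$ tends to one, by \eqref{eq:DH} and (F1). For fixed $A$, we have just shown that $F_{r_A}$ converges in distribution to $\Xi(B_A)/A$. Since the means converge too, these nonnegative functions are uniformly integrable. By Lemma~\ref{lem:moments},
\[
 \lim_{X\to\infty}\|F_{r_A}-1\|_1=\EE\,|\Xi(B_A)/A-1|\le A^{-1/2}.
\]
For $r>r_A$ the triangle inequality gives
\[
 \int_{D(z,r-r_A)}F_{r_A}\,d\mu\le\mu_rF_r(z)\le\int_{D(z,r+r_A)}F_{r_A}\,d\mu .
\]
Averaging over discs of a fixed radius is a contraction on $L^1(\cS)$, and $\mu_{r\pm r_A}/\mu_r\to1$ when $Xr^2\to\infty$. Hence $\limsup\|F_r-1\|_1\le2A^{-1/2}$ for every $A$, and $F_r\to1$ in $L^1$. Finally $0\le N_X\le\widetilde N_X$, with equality outside a set whose area tends to zero with $r$.
\end{proof}

\section{Nearly complex planes}\label{sec:planes}

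Two forms with unusually close shapes span a plane that, after rescaling, is nearly a complex line in $\C^2$. In this section we show, with a power saving, that such planes are rare. If many of them occur near one point, there is an integral bivector $u$ for which $\phi_u$ is very small there. We first show that this seldom happens.

\begin{lemma}\label{lem:avoid}
Let $\tau$ be sufficiently large, $H\ge1$ and $0<\eps<1$. Let $\mathcal B(\tau,H,\eps)$ be the set of $z_0\in\cF\cap\fS(\tau^{1/3})$ for which some nonzero $u\in\wedge^2V_\Z$ satisfies
\begin{equation}\label{eq:flat}
 \|u\|_{z_0,\tau}\le H,\qquad\sup_{D(z_0,\tau^{-2})}|\phi_u|\le\eps\tau^{-2}.
\end{equation}
Then $\mu(\mathcal B(\tau,H,\eps))\ll H^6\eps^{1/2}$.
\end{lemma}
\begin{proof}
Fix $u$, and let $\mathcal B_u$ be the set of $z_0\in\cF\cap\fS(\tau^{1/3})$ satisfying \eqref{eq:flat}. For $z_0\in\mathcal B_u$, let $r\le1/5$ be the largest radius such that $|\phi_u|\le\tau^{-2}$ on $D=D(z_0,r)$. Then $r\ge\tau^{-2}$. By \eqref{eq:height} and Lemma~\ref{lem:curvature},
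\begin{equation}\label{eq:usize}
 \tau^{-2/3}\ll\|g_{z_0}u\|\ll r^{-2}\tau^{-2}.
\end{equation}
Thus $r\ll\tau^{-2/3}$. It follows that $\sup_D|\phi_u|=\tau^{-2}$. Since $\Im z_0\le\tau^{2/9}$, it also follows that $D\subset\fS(\tau)$.

We claim that $\|u\|_{z,\tau}\ll H$ for all $z\in D$. With a suitable choice of $g_z$,
\[
 g_zu=g_{z_0}u+O(r\|g_{z_0}u\|)=g_{z_0}u+O(1),
\]
by \eqref{eq:usize} and $r\ge\tau^{-2}$. This bounds the five coordinates that $a_\tau$ does not expand. The sixth coordinate of $a_\tau g_zu$ is $\tau^2\phi_u(z)$, which has modulus at most one. The claim follows.

By the Vitali lemma, we can choose disjoint discs $D$ of this kind whose fivefold enlargements cover $\mathcal B_u$. Lemma~\ref{lem:curvature} shows that each enlargement meets $\mathcal B_u$ in area $O(\eps^{1/2}\mu(D))$. Hence
\[
 \mu(\mathcal B_u)\ll\eps^{1/2}\mu\{z\in\fS(\tau):\|u\|_{z,\tau}\ll H\}.
\]
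Now sum over $u$ and apply Lemmas~\ref{lem:count} and~\ref{lem:short}.
\end{proof}

For $s\ge1$ and $\eta>0$, let $E(s,\eta)$ be the set of $z\in\HH$ for which there are linearly independent $f_1,f_2\in V_\Z$ with
\begin{equation}\label{eq:E}
 |\alpha(g_zf_j)|\le s,\qquad|\beta(g_zf_j)|\le\eta/s\qquad(j=1,2).
\end{equation}
Let $E^+(s,\eta)$ be the union of the discs $D(z,s^{-2})$ with $z\in E(s,\eta)$. Both sets are $\Gamma$-invariant.

\begin{proposition}\label{prop:planes}
One has $\mu(E^+(s,\eta)\cap\cF)\ll(\eta+s^{-1})^{1/80}$.
\end{proposition}
\begin{proof}
We may assume that $\theta=\eta+s^{-1}$ is small. Put
\[
 R=\theta^{-1/40},\qquad\tau=sR^{-1/2},
\]
so that $\eta+R^2\tau^{-2}\ll\theta$. Let $\psi(z_0)$ be the relative area of $E^+(s,\eta)$ in $D(z_0,\tau^{-2})$. By $\Gamma$-invariance,
\[
 \mu(E^+(s,\eta)\cap\cF)=\int_\cF\psi\,d\mu.
\]
Let $C$ be a large absolute constant. Discard all $z_0\in\cF$ for which
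\[
 Y(z_0)>\tau^{1/3},\quad\text{or}\quad\fa(z_0,\tau)>R,\quad\text{or}\quad
 z_0\in\mathcal B(\tau,CR^2,CR^8\theta).
\]
By Lemmas~\ref{lem:short} and~\ref{lem:avoid}, the discarded set has area
\[
 \ll\tau^{-2/9}+R^{-4}+R^{16}\theta^{1/2}\ll\theta^{1/10}.
\]
It suffices to prove that $\psi(z_0)\ll R^{-1/2}$ for every remaining $z_0$.

Write $g_0=g_{z_0}$ and $\Lambda=a_\tau g_0V_\Z$. On $D(z_0,2\tau^{-2})$ use the coordinate $\xi=\tau^2\fc(g_0z)$, which has modulus at most one, and choose $g_z=p_{\xi/\tau^2}^{-1}g_0$. By Lemma~\ref{lem:local}(a),
\begin{equation}\label{eq:frames}
 a_\tau g_0=\bigl(n(\xi)+O(\tau^{-2})\bigr)a_\tau g_z .
\end{equation}
Let $\mathcal P$ be the set of coordinates of the points of $E(s,\eta)\cap D(z_0,2\tau^{-2})$. Every point counted by $\psi(z_0)$ has coordinate within $O(1/R)$ of $\mathcal P$. Put
\[
 \mathbf v(\xi)=(1,\Re\xi,\Im\xi,|\xi|^2).
\]

Suppose that some unit vector $\mathbf c\in\R^4$ satisfies $|\mathbf c\cdot\mathbf v(\xi)|\le1/R$ on $\mathcal P$. Then $|\mathbf c\cdot\mathbf v(\xi)|\ll1/R$ at every point counted by $\psi(z_0)$. The Remez inequality gives $\psi(z_0)\ll R^{-1/2}$, as required.

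We now assume that there is no such vector, and derive a contradiction. We can choose $\xi_1,\dots,\xi_4\in\mathcal P$ in turn, so that each $\mathbf v(\xi_j)$ is at distance more than $1/R$ from the span of its predecessors. Thus
\begin{equation}\label{eq:det}
 |\det(\mathbf v(\xi_1),\dots,\mathbf v(\xi_4))|\ge R^{-4}.
\end{equation}

Take $\xi\in\mathcal P$, with forms $f_1,f_2$ as in \eqref{eq:E}. The vectors $a_\tau g_zf_j$ have $|\alpha|\le R^{1/2}$ and $|\beta|\le\eta R^{-1/2}$. Their exterior product is therefore $be_{12}+O(\eta)$, with $|b|\le R$. By \eqref{eq:frames}, the nonzero vector $v=a_\tau g_0(f_1\wedge f_2)\in\wedge^2\Lambda$ satisfies
\begin{equation}\label{eq:v}
 v=b\,e(\xi)+O(\theta),
\end{equation}
where
\[
 e(\xi)=n(\xi)e_{12}
 =e_{12}+\Re\xi\,(e_{14}-e_{23})-\Im\xi\,(e_{13}+e_{24})+|\xi|^2e_{34}.
\]
In particular $\|v\|\ll R$. Since $\|v\|$ is the covolume of a rank two sublattice of $\Lambda$, we also have $\|v\|\gg\fa(z_0,\tau)^{-2}\ge R^{-2}$. Hence $|b|\gg R^{-2}$.

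Let $v_1,\dots,v_4$ be the vectors obtained from $\xi_1,\dots,\xi_4$. The symmetric convex set
\[
 \{u'\in\wedge^2V:\ \|u'\|\le H,\ \ |u'\wedge v_j|<1/m\ \text{ for }1\le j\le4\}
\]
has volume $\gg H^2R^{-4}$ for $H\ge1$. The lattice $\wedge^2\Lambda$ has fixed covolume, and its exterior pairing takes values in $m^{-1}\Z$. By Minkowski's theorem it contains a nonzero $u'=a_\tau g_0u$, with $u\in\wedge^2V_\Z$, such that
\[
 \|u'\|\ll R^2,\qquad u'\wedge v_j=0\quad(1\le j\le4).
\]
Write $u'\wedge e(\xi)=\mathbf c'\cdot\mathbf v(\xi)$. From \eqref{eq:v} and $|b|\gg R^{-2}$ we get $|\mathbf c'\cdot\mathbf v(\xi_j)|\ll R^4\theta$. Then \eqref{eq:det} and Cramer's rule give $|\mathbf c'|\ll R^8\theta$. For every $z\in D(z_0,\tau^{-2})$, equation \eqref{eq:frames} now yields
\[
 \tau^2\phi_u(z)=(a_\tau g_zu)\wedge e_{12}=u'\wedge e(\xi)+O(R^2\tau^{-2})\ll R^8\theta .
\]
These implied constants do not depend on $C$. For large $C$ we conclude that $z_0\in\mathcal B(\tau,CR^2,CR^8\theta)$, which is a contradiction.
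\end{proof}

\section{Uniform integrability and pair correlation}\label{sec:pairs}

A lattice with two independent vectors of length $\eps$ can have $\eps^{-4}$ pairs of points in the unit ball. Lemma~\ref{lem:short} bounds the probability of this event by $\eps^4$, which is not enough for uniform integrability. We gain a power of $\eps$ when the shapes are distinct.

\begin{lemma}\label{lem:two-short}
Let $Z(t,\eps)$ be the set of $z\in\cF$ for which there are $f_1,f_2\in V_\Z$ with $\|f_j\|_{z,t}\le\eps$ whose real span contains two irreducible admissible integral forms $f,f'$ with $z_f\ne z_{f'}$. There is an absolute $\delta>0$ such that
\[
 \mu(Z(t,\eps))\ll\eps^{4+\delta}\qquad(t\ge1,\ 0<\eps\le1).
\]
\end{lemma}
\begin{proof}
We may assume that $\eps$ is small and the set is nonempty. Put $s=\eps t$ and let $z\in Z(t,\eps)$. The forms $f_1,f_2$ are independent, so $z\in E(s,\eps^2)$. Their span contains an irreducible form, so one of them does not vanish at $(1,0)$. By \eqref{eq:height},
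\begin{equation}\label{eq:Ys}
 Y(z)\ll s,\qquad\|g_zf_j\|\gg s^{-1},\qquad\|f_j\|\ll s^2 .
\end{equation}
Since $|\beta(g_zf_j)|\le\eps^2/s$, Lemma~\ref{lem:local}(b) shows that $f_j$ is admissible and
\begin{equation}\label{eq:close}
 d(z,z_{f_j})\ll\eps^2s^{-1}|\Disc f_j|^{-1/4}.
\end{equation}

If $z_{f_1}$ and $z_{f_2}$ were the same point $z'$, the span would be $g_{z'}^{-1}\Pi$, and all its nonzero forms would have the point $z'$. So they are distinct. By \eqref{eq:Ys} they are roots of nonzero integral polynomials of degree at most three with coefficients $O(s^4)$. Liouville's inequality, \eqref{eq:Ys} and \eqref{eq:close} give
\[
 s^{-b_0}\ll|z_{f_1}-z_{f_2}|\ll\eps^2
\]
for an absolute $b_0\ge1$. Thus $s$ is large, and by Proposition~\ref{prop:planes} the set $\Omega=E^+(s,\eps^2)\cap\fS$ satisfies
\begin{equation}\label{eq:Omega}
 \mu(\Omega)\ll\eps^{1/(40b_0)}.
\end{equation}

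Let $\mathcal C$ be the set of $\Gamma$-classes of all forms $f_1$ that occur as $z$ varies. For each class choose one such $f_1$ and a corresponding $z$. The disc $D(z,s^{-2})$ lies in $\Omega\cap\fS(Cs)$ for an absolute $C$. By Lemma~\ref{lem:local}(a), $\|f_1\|_{z',s}\ll1$ for every $z'$ in this disc. Hence Lemmas~\ref{lem:count} and~\ref{lem:short} give
\[
 |\mathcal C|\,s^{-4}\ll\int_{\Omega\cap\fS(Cs)}\fa(z',s)^2\,d\mu(z')\ll\mu(\Omega)^{1/2}.
\]
By (F3), the $j$th smallest absolute discriminant in $\mathcal C$ is $\gg j$. Covering $Z(t,\eps)$ modulo $\Gamma$ by the discs in \eqref{eq:close}, we obtain
\[
 \mu(Z(t,\eps))\ll\eps^4s^{-2}\sum_{f\in\mathcal C}|\Disc f|^{-1/2}
 \ll\eps^4s^{-2}|\mathcal C|^{1/2}\ll\eps^4\mu(\Omega)^{1/4}.
\]
Now apply \eqref{eq:Omega}.
\end{proof}

\begin{proposition}\label{prop:tail}
Fix $C\ge1$. Let $J_t(z)$ be the number of pairs of irreducible admissible integral forms $f,f'$ with $z_f\ne z_{f'}$ and $\|f\|_{z,t},\|f'\|_{z,t}\le C$. There is an absolute $\delta'>0$ such that
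\[
 \mu\{z\in\cF:J_t(z)>T\}\ll_CT^{-1-\delta'}\qquad(t,T\ge1).
\]
\end{proposition}
\begin{proof}
Suppose that $J_t(z)>T$. An irreducible form does not vanish at $(1,0)$, so $Y(z)\ll_Ct$ by \eqref{eq:height}. Let $W$ be the real span of the forms that occur, and put $j=\dim W\ge2$. Let $\lambda_1'\le\dots\le\lambda_j'$ be the successive minima of $W\cap V_\Z$ for $\|\cdot\|_{z,t}$. Then $\lambda_k\le\lambda_k'\le C$ for $k\le j$, and
\[
 J_t(z)\ll_C(\lambda_1'\cdots\lambda_j')^{-2}.
\]
If $j\ge3$, the right side is $\ll\fa(z,t)^2$. By Lemma~\ref{lem:short}, such $z$ occupy area $O_C(T^{-2})$.

If $j=2$, fix a small $\gamma>0$. Either $\lambda_1\ll_CT^{-1/4-\gamma}$, or $\lambda_2'\le T^{-1/4+\gamma}$ and hence $z\in Z(t,T^{-1/4+\gamma})$. By Lemmas~\ref{lem:short} and~\ref{lem:two-short}, these cases occupy area
\[
 \ll_C T^{-1-4\gamma}+T^{-(1/4-\gamma)(4+\delta)}.
\]
For small $\gamma$ both exponents are less than $-1$.
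\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(iii)}]
Put
\[
 C_X(z)=\#\{(f,f')\in\cR(X)^2:\ d(z,z_f)\le r_1,\ \ 0<d(z_f,z_{f'})\le r_A\}.
\]
Choose $z$ uniformly from a set $\Omega\subset\cF_0$ of positive area. Near $i$, the distance multiplied by $\sqrt\varrho$ is asymptotic to Euclidean distance in the coordinate $2\sqrt\varrho\,\fc$. By Lemma~\ref{lem:moments}, $\Xi$ is simple and almost surely has no point or pair on the boundary of the conditions below. Since $\widetilde\Xi_X\to\Xi$, the variable $C_X(z)$ converges in distribution to the number of pairs $\xi,\xi'$ of points of $\Xi$ with
\[
 \xi\in B_1,\qquad0<\pi|\xi-\xi'|^2\le A .
\]
This number has mean $A$, again by Lemma~\ref{lem:moments}. By Lemma~\ref{lem:local}(c), $C_X\le J_t$ for $t=X^{1/4}$ and some $C=C(A)$. Proposition~\ref{prop:tail} shows that the $C_X$ are uniformly integrable, and therefore
\begin{equation}\label{eq:pair-mean}
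 \int_\Omega C_X\,d\mu\longrightarrow A\mu(\Omega).
\end{equation}

Let $\mathcal N$ be the number of pairs of fields in (iii). Let $\widetilde{\mathcal N}$ be the number of $\PGL_2(\Z)$-orbits of pairs in $\cR(X)^2$ with $0<d(z_f,z_{f'})\le r_A$. Each pair of fields gives at least one orbit, so $\mathcal N\le\widetilde{\mathcal N}$. The action on these pairs is free by (F1), since an element of order three has only one fixed point in $\HH$. Unfolding gives
\begin{equation}\label{eq:pair-unfold}
 \mu_{r_1}\mathcal N\le\mu_{r_1}\widetilde{\mathcal N}=\int_{\cF_0}C_X\,d\mu .
\end{equation}

Now let $\Omega$ be a compact subset of the interior of $\cF_0$. For large $X$, every pair counted by $C_X(z)$ with $z\in\Omega$ has both its points in that interior. Such a pair is determined by its two fields, and these are counted by $\mathcal N$. Thus $\int_\Omega C_X\,d\mu\le\mu_{r_1}\mathcal N$. Apply \eqref{eq:pair-mean} to both bounds, and let $\Omega$ exhaust the interior of $\cF_0$. Since $\mu_{r_1}\sim1/\varrho$, we obtain $\mathcal N\sim A\varrho\,\mu(\cS)\sim A|\cK(X)|$.
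\end{proof}

\section{Exceptional shapes}\label{sec:exceptional}

The shape of a totally real field is a root of an integral Hessian, and hence a CM point. For a CM point $z$, let $q_z$ be the primitive positive definite integral quadratic form with root $z$, and let $-\Delta_z$ be its discriminant. The class number bound $h(-\Delta)\ll\Delta^{1/2+\eps}$ gives
\begin{equation}\label{eq:CMsum}
 \sum_{z\in\cS\text{ CM}}\Delta_z^{-2}<\infty.
\end{equation}

\begin{lemma}\label{lem:repeated}
Take the sign $+$ and a CM point $z\in\HH$. There are $O(X/\Delta_z^2)$ pairs of distinct $f,f'\in\cR(X)$ with $z_f=z_{f'}=z$, uniformly in $z$.
\end{lemma}
\begin{proof}
Suppose that there is such a pair. Its members are primitive, hence independent. So the lattice $g_zV_\Z\cap\Pi$ has two independent vectors in the disc $|\alpha|\le X^{1/4}$. If its covolume is $v$, it has $O(X^{1/2}/v)$ vectors there.

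The Jacobian $\partial(f_1,f_2)/\partial(x,y)$ is alternating, bilinear and $G$-equivariant. On $\Pi$ it is a fixed nonzero multiple of the area form times $(x^2+y^2)^2$. A basis of $V_\Z\cap g_z^{-1}\Pi$ therefore has Jacobian $\pm cv\Delta_z^{-1}q_z^2$, with an absolute $c\ne0$. This quartic is integral and $q_z^2$ is primitive, so $v\gg\Delta_z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(iv)}]
A complex cubic field is isomorphic to $\Q(z_f)$, and so is determined by its shape. For the sign $+$, let $n_z(X)$ be the number of fields in $\cK(X)$ of shape $z$. Bhargava and Shnidman \cite[Theorem~4]{BS} prove, for each CM point $z\in\cS$, that
\[
 n_z(X)=c_zX^{1/2}+o(X^{1/2}).
\]
Their constant $c_z\ge0$ is explicit, and it is positive for the hexagonal shape. By Lemma~\ref{lem:repeated}, $n_z(X)(n_z(X)-1)\ll X\Delta_z^{-2}$. Dominated convergence and \eqref{eq:CMsum} give
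\begin{equation}\label{eq:c0}
 \frac1X\sum_zn_z(X)(n_z(X)-1)\longrightarrow c_0:=\sum_{z\in\cS\text{ CM}}c_z^2,
\end{equation}
and $0<c_0<\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weyl}]
Put $r=1/(2T)$ and
\[
 F(z)=\sum_{K\in\cK(X)}\#\{\gamma\in\PGL_2(\Z):d(z,\gamma z_K)\le r\},
\]
where a lift of each $z_K$ to $\HH$ has been fixed. By (F1), $F\le3\widetilde N_X(\cdot,r)$. Unfolding bounds $\int_\cS F^2\,d\mu$ by $9\mu_r$ times the number of orbits of pairs in $\cR(X)^2$ with $d(z_f,z_{f'})\le X^{-1/2}$. By \eqref{eq:pair-mean} and \eqref{eq:pair-unfold}, there are $O(X)$ such orbits at positive distance. By \eqref{eq:DH}, \eqref{eq:CMsum} and Lemma~\ref{lem:repeated}, there are $O(X)$ at distance zero. Hence $\int_\cS F^2\,d\mu\ll r^2X$.

If $\varphi$ has eigenvalue $\frac14+\nu^2$, the mean value property of Laplace eigenfunctions gives
\[
 \int_\cS F\varphi\,d\mu=W_X(\varphi)\int_{D(i,r)}(\Im z)^{1/2+i\nu}\,d\mu .
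\]
For real $\nu$ with $|\nu|\le T$, the last integral has real part $\gg r^2$. The corollary follows from Bessel's inequality for the spectral decomposition of $L^2(\cS)$.
\end{proof}

\begin{proposition}\label{prop:holes}
Let $z\in\cS$ be a CM point. For either sign, every $K\in\cK(X)$ with $z_K\ne z$ satisfies $d(z,z_K)\gg_zX^{-1/4}$.
\end{proposition}
\begin{proof}
Lift $z$ to $\HH$. For the sign $-$, the plane $g_z^{-1}\Pi$ consists of the products of $q_z$ with linear forms. For the sign $+$, it is the orthogonal complement of that plane for $[\,,]$. In both cases it is rational, so $\beta(g_zV_\Z)$ is discrete. If $f\in\cR(X)$ and $z_f\ne z$ is close to $z$, the proof of Lemma~\ref{lem:local} gives
\[
 1\ll_z|\beta(g_zf)|\ll d(z,z_f)X^{1/4}.\qedhere
\]
\end{proof}

\appendix
\section{Comparison with the Poisson process}\label{app:poisson}

Lemma~\ref{lem:moments} shows that $\Xi$ has the first two moments of a Poisson process. The remaining assertions of Theorem~\ref{thm:main}(v) come from two parts of the cusp. Write $h=o\operatorname{diag}(d_1,\dots,d_4)\,n$, with $o\in\SO(4)$ and $n$ upper unipotent with entries of modulus at most one. Haar measure has density $\prod_{j<k}d_j/d_k$ with respect to the Haar measures of the three factors. A set on which the ratios $d_j/d_{j+1}$ are bounded above maps to $\SL_4(\R)/\SL_4(\Z)$ with bounded multiplicity.

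\begin{proposition}
For $A\ge1$ one has $\EE\,\Xi(B_A)^4=\infty$ and $\mathbb P(\Xi(B_A)=0)\gg A^{-2}$.
\end{proposition}
\begin{proof}
Put $R=\kappa^{-1}(A/\pi)^{1/2}$ and $\Omega=\{0<|\alpha|\le1,\ |\beta|\le R|\alpha|\}$. Let $N(h)$ be the number of primitive vectors of $h\Z^4$ in $\Omega$. The group $\SL_4(\widehat\Z)$ is transitive on the primitive vectors of $\widehat\Z^4$. So the conditional mean of $\Xi(B_A)$, given the lattice $h\Z^4$, is a fixed positive multiple of $N(h)$. By Jensen's inequality it suffices to show that $\EE\,N^4=\infty$.

For large $L$, take $d_1,d_2,d_3\in[L^{-1},2L^{-1}]$, so that $d_4\asymp L^3$. Restrict $o$ to a nonempty open set on which the span of its first three columns meets $\Omega$ in a set containing a three-dimensional ball of fixed radius. These $h$ have probability $\gg L^{-12}$. For each of them, that ball contains $\gg L^3$ primitive lattice vectors. Hence $T^4\,\mathbb P(N\ge T)$ does not tend to zero as $T\to\infty$, and $\EE\,N^4=\infty$.

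Next, $\Xi(B_A)=0$ whenever $h\Z^4$ misses $\Omega$. By invariance of Haar measure, we may replace $\Omega$ by $\Omega'=\{\alpha\ne0,\ |\beta|\le|\alpha|\le R^{1/2}\}$. Put $L=2R^{1/2}$, and take $d_3,d_4\in[L,2L]$ and $d_1\asymp d_2\asymp L^{-1}$. Restrict $o$ to a nonempty open set on which $|\beta|>|\alpha|$ for every nonzero vector in the span of its first two columns. Lattice vectors in this span miss $\Omega'$. All other lattice vectors have length at least $L$, and miss it too. These $h$ have probability $\gg L^{-8}\asymp A^{-2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH} M. Bhargava and P. Harron, \emph{The equidistribution of lattice shapes of rings of integers in cubic, quartic, and quintic number fields}, Compos. Math. \textbf{152} (2016), 1111--1120.

\bibitem{BST} M. Bhargava, A. Shankar and J. Tsimerman, \emph{On the Davenport--Heilbronn theorems and second order terms}, Invent. Math. \textbf{193} (2013), 439--499.

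\bibitem{BS} M. Bhargava and A. Shnidman, \emph{On the number of cubic orders of bounded discriminant having automorphism group $C_3$, and related problems}, Algebra Number Theory \textbf{8} (2014), 53--88.

\bibitem{BG} Yu. A. Brudnyi and M. I. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. \textbf{7} (1973), 345--356.

\bibitem{DM} S. G. Dani and G. A. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. \textbf{16} (1993), 91--137.

\bibitem{DH} H. Davenport and H. Heilbronn, \emph{On the density of discriminants of cubic fields. II}, Proc. Roy. Soc. London Ser. A \textbf{322} (1971), 405--420.

\bibitem{EMV} D. El-Baz, J. Marklof and I. Vinogradov, \emph{The distribution of directions in an affine lattice: two-point correlations and mixed moments}, Int. Math. Res. Not. (2015), 1371--1400.

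\bibitem{EM} N. D. Elkies and C. T. McMullen, \emph{Gaps in $\sqrt n \bmod 1$ and ergodic theory}, Duke Math. J. \textbf{123} (2004), 95--139.

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori}, Ann. of Math. \textbf{161} (2005), 679--725.

\bibitem{EMS} A. Eskin, S. Mozes and N. Shah, \emph{Unipotent flows and counting lattice points on homogeneous varieties}, Ann. of Math. \textbf{143} (1996), 253--299.

\bibitem{H17} R. Hough, \emph{Maass form twisted Shintani $\mathcal L$-functions}, Proc. Amer. Math. Soc. \textbf{145} (2017), 4161--4174.

\bibitem{H19} R. Hough, \emph{The shape of cubic fields}, Res. Math. Sci. \textbf{6} (2019); arXiv:1705.06393.

\bibitem{HL20} R. Hough and E. H. Lee, \emph{Eisenstein series twisted Shintani zeta function}, arXiv:2007.03170.

\bibitem{HL24} R. Hough and E. H. Lee, \emph{Lower order terms in the shape of cubic fields}, arXiv:2409.08417.

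\bibitem{KM} D. Kleinbock and G. A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. \textbf{148} (1998), 339--360.

\bibitem{LT1} E. H. Lee and R. Takloo-Bighash, \emph{Automorphic form twisted Shintani zeta functions over number fields}, arXiv:2410.11166.

\bibitem{LT2} E. H. Lee and R. Takloo-Bighash, \emph{Automorphic form twisted Shintani zeta functions over number fields II: Eisenstein series}, arXiv:2611.36525.

\bibitem{MSt} J. Marklof and A. Str\"ombergsson, \emph{The distribution of free path lengths in the periodic Lorentz gas and related lattice point problems}, Ann. of Math. \textbf{172} (2010), 1949--2033.

\bibitem{MW} J. Marklof and M. Welsh, \emph{Fine-scale distribution of roots of quadratic congruences}, Duke Math. J. \textbf{172} (2023); arXiv:2105.02854.

\bibitem{Moore} C. C. Moore, \emph{Ergodicity of flows on homogeneous spaces}, Amer. J. Math. \textbf{88} (1966), 154--178.

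\bibitem{MS} S. Mozes and N. Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems \textbf{15} (1995), 149--159.

\bibitem{Ratner} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. \textbf{134} (1991), 545--607.

\bibitem{Shintani} T. Shintani, \emph{On Dirichlet series whose coefficients are class numbers of integral binary cubic forms}, J. Math. Soc. Japan \textbf{24} (1972), 132--188.

\bibitem{Terr} D. Terr, \emph{The distribution of shapes of cubic orders}, Ph.D. thesis, University of California, Berkeley, 1997.

\bibitem{Weil} A. Weil, \emph{Adeles and Algebraic Groups}, Progr. Math. \textbf{23}, Birkh\"auser, 1982.

\end{thebibliography}
\end{document}
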